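\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[top=1.1in,bottom=1.1in,left=1.0in,right=1.0in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{definition}[equation]{Definition}
\def\AAA{\mathbb{A}}\def\CC{\mathbb{C}}\def\FF{\mathbb{F}}\def\GG{\mathbb{G}}
\def\PP{\mathbb{P}}\def\QQ{\mathbb{Q}}\def\TT{\mathbb{T}}\def\ZZ{\mathbb{Z}}
\def\calD{\mathcal{D}}\def\calE{\mathcal{E}}\def\calH{\mathcal{H}}\def\calI{\mathcal{I}}
\def\calL{\mathcal{L}}\def\calO{\mathcal{O}}\def\calQ{\mathcal{Q}}
\def\fP{\mathfrak{P}}\def\fQ{\mathfrak{Q}}\def\fq{\mathfrak{q}}
\def\rmH{\mathrm{H}}\def\rmT{\mathrm{T}}
\def\Qbar{\overline{\QQ}}\def\Qlbar{\overline{\QQ}_{\ell}}
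\def\Sh{\mathrm{Sh}}\def\DL{\mathrm{DL}}\def\DLbar{\overline{\mathrm{DL}}}
\def\Gal{\mathrm{Gal}}\def\GL{\mathrm{GL}}\def\Frob{\mathrm{Frob}}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Divisors on compact Shimura varieties]{The Tate conjecture for divisors on compact Shimura varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This article concerns divisor classes on the reductions of a compact irreducible Shimura variety of dimension at least eleven. We show that the Picard number equals the second Betti number at a set of primes of positive density. We also prove the Tate conjecture for divisors at all but finitely many primes, provided in type $A$ that the underlying CM field satisfies a nondegeneracy condition. All signatures, all division algebras and all Hecke eigenspaces are allowed. The divisors are obtained by extending line bundles from Deligne--Lusztig varieties in the basic locus along the Ekedahl--Oort stratification.
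\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $X$ be a smooth projective variety over a finite field of characteristic $p$ with algebraic closure $\FF$, and let $\ell\neq p$ be a prime. An element of $\rmH^{2}(X_{\FF},\QQ_{\ell}(1))$ is a \emph{Tate class} if a power of Frobenius fixes it. The Tate conjecture for divisors asserts that every Tate class is a linear combination of classes of divisors on $X_{\FF}$. If $X$ is the reduction of a variety carrying holomorphic $2$-forms, the conjecture may predict divisors which do not exist in characteristic zero. The classical example, which goes back to Tate, is the following \cite{SK}. Here $\rho$ is the geometric Picard number and $b_{2}$ is the second Betti number.

\begin{theorem}[Tate, Shioda--Katsura]
Let $m\geq4$ be prime to $p$. The Fermat surface of degree $m$ in characteristic $p$ satisfies $\rho=b_{2}$ if and only if some power of $p$ is congruent to $-1$ modulo $m$.
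\end{theorem}

The condition says that complex conjugation lies in the decomposition group of $p$ in the CM field $\QQ(\mu_{m})$. In this form it makes sense for a unitary Shimura variety, and we will show that it again forces $\rho=b_{2}$ once the rank of the group is large.

There are three established ways of finding the predicted cycles on such varieties. The first is to dominate the cohomology by abelian varieties and apply Tate's theorem \cite{Tate66}. The second is to use a Kuga--Satake period map, which is adapted to the case $h^{2,0}=1$; see \cite{HYZ} and the references there. The third is to take the irreducible components of the basic locus themselves as cycles. For Shimura varieties of higher dimension, the results closest to ours are these.
\begin{itemize}
\item Tian--Xiao \cite{TX}, Helm--Tian--Xiao \cite{HTX} and Xiao--Zhu \cite{XZ} show, for large classes of Shimura varieties, that the components of the basic locus span the Tate classes of middle degree in Hecke eigenspaces whose Satake parameter at $p$ is general. Van den Hove \cite{vdH} treats certain ramified groups.
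\item Bergeron--Millson--Moeglin \cite{BMM} describe the cohomology of low degree of compact ball quotients attached to Hermitian forms in terms of special cycles and holomorphic forms, and deduce cases of the Hodge and Tate conjectures in characteristic zero.
\end{itemize}
When the dimension is large, the transcendental part of $\rmH^{2}$ comes from very non-tempered representations, whose Satake parameters are far from general. The basic locus has high codimension, so its components are not divisors. In real rank at least two the Albanese variety is trivial, and $h^{2,0}$ can be arbitrarily large. Thus none of the three methods applies directly.

\subsection{Main results}
Let $\Sh$ be a compact unitary Shimura variety of PEL type and of positive dimension, as in \S\ref{groups}. It is attached to a central simple algebra of degree $N$ over a CM field $K$. Let $L\subset\CC$ be the Galois closure of $K$, and put $\Delta=\Gal(L/\QQ)$ and $\Sigma=\Hom(K,L)$. The signature is a family $(r_{\iota})_{\iota\in\Sigma}$ with $r_{\iota}+r_{\bar\iota}=N$. We choose a CM type $\Phi\subset\Sigma$ on which $r_{\iota}\leq N/2$, and record the signature as the element $\Psi$ of the $\QQ[\Delta]$-module
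\begin{equation*}
M_{K}=\{m:\Sigma\rightarrow\QQ\ :\ m(\bar\iota)=-m(\iota)\}
\end{equation*}
given by $\Psi(\iota)=r_{\iota}$ for $\iota\in\Phi$.

\begin{definition}\label{balanced}
Let $\fP$ be a prime of $L$ with decomposition group $\Delta_{\fP}$, and put $\Psi_{\fP}=\sum_{g\in\Delta_{\fP}}g\Psi$. We say that $\fP$ is
\begin{enumerate}
\item \emph{balanced} if $\Psi_{\fP}=0$;
\item \emph{regular} if $\QQ[\Delta]\Psi_{\fP}=\QQ[\Delta]\Psi$;
\item \emph{exceptional} otherwise.
\end{enumerate}
We say that $K$ is \emph{nondegenerate} if $M_{K}$ is an irreducible $\QQ[\Delta]$-module.
\end{definition}

A prime whose decomposition group contains complex conjugation is balanced. If $K$ is nondegenerate, there are no exceptional primes. Nondegeneracy is a mild condition. It holds as soon as some rational prime splits completely in the maximal totally real subfield $F$ of $K$ and has exactly one factor which does not split in $K$. Indeed, $\Delta$ then contains the transposition of $\iota$ and $\bar\iota$ for every $\iota$, and it permutes transitively the eigenlines of these transpositions in $M_{K}$.

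\begin{theorem}[Divisors on unitary Shimura varieties]\label{main}
Suppose that $N\geq7$. Let $\fP$ be a prime of $L$ which is good in the sense of \S\ref{groups}, and let $X$ be the geometric special fiber of $\Sh$ at $\fP$.
\begin{enumerate}
\item If $\fP$ is balanced, then $\rmH^{2}(X,\QQ_{\ell}(1))$ is spanned by divisor classes.
\item If $\fP$ is regular, then the Tate classes in $\rmH^{2}(X,\QQ_{\ell}(1))$ are spanned by reductions of divisors on $\Sh_{\Qbar}$.
\end{enumerate}
In particular, if $K$ is nondegenerate, the Tate conjecture for divisors holds at every good prime.
\end{theorem}

In large dimension only groups of type $A$ give rise to holomorphic $2$-forms, so we obtain a statement about all groups. By a \emph{compact irreducible Shimura variety} we mean a compact quotient $\Gamma\backslash\calD$ of a bounded symmetric domain by a torsion-free irreducible arithmetic lattice which contains the image of a congruence subgroup of the simply connected group. Such a variety has a model over a number field. If the group has type $A_{N-1}$ with $N\geq3$, it is a special unitary group for a CM field, which we call the CM field of the variety.

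\begin{theorem}\label{main-general}
Let $S$ be a model over a number field of a compact irreducible Shimura variety of dimension at least $11$.
\begin{enumerate}
\item There is a set of rational primes of positive density such that the reduction of $S$ at every place above one of them satisfies $\rho=b_{2}$.
\item Suppose that $S$ is not of type $A$, or that $h^{2,0}(S)=0$, or that the CM field of $S$ is nondegenerate. Then the reductions of $S$ at all but finitely many places satisfy the Tate conjecture for divisors.
\end{enumerate}
\end{theorem}

For example, let $F\neq\QQ$ and take a Hermitian space of signature $(N-2,2)$ at one place and definite at the others. Then $b_{1}=0$, while $h^{2,0}>0$ at small level \cite{Anderson}. At a balanced prime we get $\rho=b_{2}>h^{1,1}$, so there are divisor classes which come neither from characteristic zero nor from an abelian variety. The other families in which transcendental classes can occur are the irreducible quotients of a product of two balls and the ball quotients, including those defined by division algebras.

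The main step is the construction of these divisors. It rests on the following criterion, in which Shimura varieties play no role.

\begin{theorem}\label{criterion}
Let $X$ be a smooth projective variety over $\FF$, written as a finite disjoint union of smooth equidimensional locally closed strata. Assume that
\begin{enumerate}
\item for every stratum $S$, the boundary $\overline{S}-S$ is a union of strata of smaller dimension;
\item every stratum $S$ of dimension at least $4$ is the non-vanishing locus of a section of an ample line bundle on $\overline{S}$.
\end{enumerate}
If $v\in\rmH^{2}(X,\QQ_{\ell}(1))$ vanishes on a dense open subset of every stratum of dimension at most $3$, then $v$ is a linear combination of divisor classes.
\end{theorem}

The Ekedahl--Oort stratification satisfies (1) and (2), the latter by the Hasse invariants of Boxer \cite{Boxer} and Goldring--Koskivirta \cite{GK}. At a balanced prime its strata of dimension at most $3$ lie in the basic locus and are dominated by Deligne--Lusztig varieties, on which every class becomes algebraic. The basic locus therefore serves as the place where line bundles are first found, and not as a supply of cycles. At a regular prime we show instead that there are no new Tate classes.

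Several ideas here have precedents. Moving between strata by means of Hasse invariants is the method used for coherent cohomology in \cite{Boxer,GK}. Our extension step is a variant of Grothendieck's Lefschetz theorem \cite{SGA2}. Frobenius is used for a similar purpose by Bhatt--de Jong \cite{BdJ}, and Lefschetz theorems are applied to the Tate conjecture for divisors by Morrow \cite{Morrow}, following de Jong. Divisor classes on singular proper schemes over finite fields, which appear in Proposition \ref{descent}, are studied by Shuddhodan--Srinivas \cite{SS}. The analysis of Galois representations in low degree follows the line of thought of \cite{BR,MR}, and we claim little novelty for its consequence in characteristic zero, Proposition \ref{char0}.

\subsection{Applications and prospects}
\subsubsection{Curves and zeta functions} By \cite[Theorem 2.9]{Tate94}, the Tate conjecture for divisors has several formal consequences. For every reduction covered by our theorems, the Tate conjecture holds for $1$-cycles, and homological and numerical equivalence agree for $1$-cycles. Moreover the order of the pole of the zeta function at $s=1$ is the rank of the N\'eron--Severi group over the ground field.

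\subsubsection{What is not proved} We do not prove the conjecture at exceptional primes. They do occur. Let $K=FK_{0}$ with $F$ real quadratic and $K_{0}$ imaginary quadratic, and let the signatures be $(N-2,2)$ and $(N,0)$. Then the primes inert in both $F$ and $K_{0}$ are exceptional. We also do not treat non-compact Shimura varieties, or unitary groups with $N\leq6$.

\subsection{Notations and conventions}
\begin{itemize}
\item We write $\FF$ for an algebraic closure of $\FF_{p}$. Varieties need not be connected, and cohomology of schemes is \'etale. We fix an isomorphism $\Qlbar\cong\CC$. Frobenius elements are geometric.
\item For $Z$ of finite type over $\FF$, Tate classes and weights are defined using any model over a finite field. A class in $\rmH^{2}(Z,\QQ_{\ell}(1))$ is \emph{algebraic} if it is a $\QQ_{\ell}$-linear combination of first Chern classes of line bundles. If $Z$ is smooth, purity shows that a class is algebraic if and only if it vanishes on a dense open subset.
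\item A \emph{rational map} from a smooth variety $Y$ over $\FF$ is allowed to be defined only on the perfection of a dense open subset. It becomes a rational map in the usual sense on a Frobenius twist of $Y$, which has the same cohomology and the same algebraic classes.
\end{itemize}

\section{Unitary Shimura varieties}
\subsection{Unitary groups}\label{groups}
We fix a PEL datum $(B,*,V,\langle\cdot,\cdot\rangle,h)$ of type $A$ as in \cite{Kottwitz}. Thus $B$ is a simple $\QQ$-algebra whose center is a CM field $K$, with maximal totally real subfield $F$, and $\End_{B}(V)$ is central simple of some degree $N$ over $K$. Let $G$ be the group of $B$-linear similitudes of $V$ with rational multiplier and let $\mu$ be the Hodge cocharacter. We assume that $G^{\mathrm{ad}}$ is anisotropic over $\QQ$. For a neat open compact subgroup $U\subset G(\AAA_{f})$ we let $\Sh$ be the canonical model of level $U$. It is smooth and projective over the reflex field, which is contained in $L$, and its dimension is
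\begin{equation*}
d=\sum_{\iota\in\Phi}r_{\iota}(N-r_{\iota}).
\end{equation*}
We assume throughout that $d>0$ and $N\geq7$.

A prime $\fP$ of $L$ above $p$ is \emph{good} if $p$ is odd, the PEL datum is unramified at $p$, and $U=U_{p}U^{p}$ with $U_{p}$ hyperspecial. Then $\Sh$ has a smooth projective integral model at $\fP$ \cite{Kottwitz,Lan}. We denote its special fiber over $\FF$ by $X$.

\subsection{Ekedahl--Oort strata}
Let $\breve\QQ_{p}$ be the completed maximal unramified extension of $\QQ_{p}$, with Frobenius $\sigma$. Let $\breve U\subset G(\breve\QQ_{p})$ be the hyperspecial subgroup given by $U_{p}$, and let $\breve I\subset\breve U$ be a $\sigma$-stable Iwahori subgroup. The Iwahori--Weyl group is $W_{a}\rtimes\Omega$, where $W_{a}$ is the affine Weyl group and $\Omega$ consists of the elements of length zero. We write $l$ for the length function, and $\tau\in\Omega$ for the element such that the translation by $\mu$ lies in $W_{a}\tau$.

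\begin{theorem}\label{EO}
There are a finite set $\calE\subset W_{a}\tau$ and a decomposition $X=\bigsqcup_{w\in\calE}X_{w}$ into locally closed subvarieties with the following properties.
\begin{enumerate}
\item A point lies in $X_{w}$ if and only if the Frobenius of its Dieudonn\'e module is $\breve U$-$\sigma$-conjugate to an element of $\breve Iw\breve I$.
\item The stratum $X_{w}$ is smooth of pure dimension $l(w)$, and its boundary is a union of strata of smaller dimension.
\item The stratum $X_{w}$ is the non-vanishing locus of a section of a positive power of the ample Hodge line bundle on $\overline{X}_{w}$.
\end{enumerate}
\end{theorem}
\begin{proof}
For (1) and (2) see \cite{Viehmann,VW}, or \cite[Theorem C]{SYZ} for this parametrization. For (3) see \cite[\S I.2]{GK} or \cite{Boxer}.
\end{proof}

\subsection{Small strata at a balanced prime}
Conjugation by $\tau$ composed with $\sigma$ is an automorphism of the affine Dynkin diagram, which we denote by $\tau\sigma$. For $w\in W_{a}\tau$, let $\supp_{\sigma}(w)$ be the smallest $\tau\sigma$-stable set of simple reflections which contains those occurring in a reduced expression of $w\tau^{-1}$.

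\begin{lemma}\label{support}
Suppose that $\fP$ is balanced and $l(w)\leq3$. Then $\supp_{\sigma}(w)$ is a disjoint union of finite Dynkin diagrams of type $A$.
\end{lemma}
\begin{proof}
The affine Dynkin diagram is a disjoint union of $N$-gons indexed by the embeddings of $F$, and $\tau$ rotates each of them. Let $\mathfrak p$ be a prime of $F$ above $p$, of degree $f$. Then $\sigma$ permutes the $f$ polygons belonging to $\mathfrak p$ cyclically, and $(\tau\sigma)^{f}$ preserves each of them.

If $\mathfrak p$ is inert in $K$, then $\sigma^{f}$ acts on these polygons by reflections. Hence so does $(\tau\sigma)^{f}$.

Suppose that $\mathfrak p$ splits in $K$ and choose a prime of $K$ above it. The embeddings $\iota$ for which $\iota^{-1}\fP$ is the chosen prime form a $\Delta_{\fP}$-orbit $O\subset\Sigma$. The choice identifies the relevant factor of $G^{\mathrm{ad}}_{\QQ_{p}}$ with a restriction of scalars of $\mathrm{PGL}_{N}$, and so orients the $f$ polygons compatibly with $\sigma$. Up to a common sign, $\tau$ rotates them by the numbers $r_{\iota}$ for $\iota\in O$. Therefore $(\tau\sigma)^{f}$ is the rotation by $\pm\sum_{\iota\in O}r_{\iota}$. We have $r_{\iota}\equiv\Psi(\iota)$ modulo $N$, and $\sum_{\iota\in O}\Psi(\iota)=0$ because $\fP$ is balanced. So this rotation is trivial.

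In both cases a $\tau\sigma$-orbit meets each polygon in at most two vertices. The set $\supp_{\sigma}(w)$ is a union of at most three orbits, so it contains at most $6<N$ vertices of each polygon.
\end{proof}

\begin{proposition}\label{dominate}
Suppose that $\fP$ is balanced, and let $w\in\calE$ with $l(w)\leq3$. There is a Deligne--Lusztig variety $Y(w)$ of dimension $l(w)$, for a reductive group over $\FF_{p}$ all of whose simple factors have type $A$, such that every irreducible component of $X_{w}$ is dominated by a component of the perfection of $Y(w)$.
\end{proposition}
\begin{proof}
By Lemma \ref{support} there is a parahoric subgroup $\breve P\supset\breve I$ of type $\supp_{\sigma}(w)$. It is stable under $\tau\sigma$, and $\breve Iw\breve I\subset\breve P\tau$. By Lang's theorem every element of $\breve P\tau$ is $\sigma$-conjugate to $\tau$. So $X_{w}$ lies in the basic locus.

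Let $J$ be the $\sigma$-centralizer of $\tau$. By \cite[Proposition 2.2.1]{GH} we have
\begin{equation*}
\{g\breve I:g^{-1}\tau\sigma(g)\in\breve Iw\breve I\}=\bigsqcup_{j\in J/(J\cap\breve P)}jY(w),
\end{equation*}
where $Y(w)\subset\breve P/\breve I$ is the classical Deligne--Lusztig variety of $w\tau^{-1}$ for the reductive quotient of $\breve P$ with the Frobenius $\tau\sigma$. The perfection of the reduced basic Rapoport--Zink space is the affine Deligne--Lusztig variety of $(\tau,\mu)$ in the Witt vector Grassmannian $G(\breve\QQ_{p})/\breve U$ \cite[\S3]{Zhu}. By Theorem \ref{EO} (1), the part of it lying over $X_{w}$ is the image of the displayed set.

The uniformization theorem \cite[Theorem 6.30]{RZ} now shows that $X_{w}$ is covered by the images of morphisms from the perfection of $Y(w)$, indexed by
\begin{equation*}
G'(\QQ)\backslash\bigl(J/(J\cap\breve P)\times G(\AAA_{f}^{p})/U^{p}\bigr).
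\end{equation*}
Here $G'$ is an inner form of $G$ with $G'(\AAA_{f})=J\times G(\AAA_{f}^{p})$. This index set is finite, so every generic point of $X_{w}$ lies in one of the images.
\end{proof}

\section{Deligne--Lusztig varieties of small dimension}
\subsection{Transcendental cohomology}
For a smooth projective variety $Y$ over $\FF$ and $i\in\{1,2\}$, let $\rmT^{i}(Y)$ be the image of $\rmH^{i}(Y,\Qlbar)$ in $\varinjlim_{Y^{\circ}}\rmH^{i}(Y^{\circ},\Qlbar)$, where $Y^{\circ}$ runs through the dense open subsets. Thus $\rmT^{1}(Y)=\rmH^{1}(Y,\Qlbar)$, and $\rmT^{2}(Y)$ is the quotient of $\rmH^{2}(Y,\Qlbar)$ by the algebraic classes.

\begin{definition}
We say that $Y$ is \emph{$2$-supersingular} if a power of Frobenius acts on $\rmT^{1}(Y)$ by a power of $p$, and $\rmT^{2}(Y)=0$.
\end{definition}

\begin{lemma}\label{birational}
Let $Y$ and $Y'$ be smooth projective varieties over $\FF$, and let $i\in\{1,2\}$.
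\begin{enumerate}
\item A rational map $f:Y'\dashrightarrow Y$ induces a pullback $\rmH^{i}(Y,\Qlbar)\rightarrow\rmT^{i}(Y')$.
\item If $f$ is dominant and generically finite, it induces an injection $\rmT^{i}(Y)\rightarrow\rmT^{i}(Y')$. If moreover $f$ is generically the quotient by a finite group $A$ of automorphisms of $Y'$, up to a universal homeomorphism, then the image is $\rmT^{i}(Y')^{A}$.
\item If $Y$ and $Y'$ are $2$-supersingular, then so is $Y\times Y'$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $f$ is defined outside a subset of codimension at least $2$, and removing such a subset does not change $\rmH^{i}$ for $i\leq2$. This gives (1). In (2), the closure of the graph of $f$ defines a map $f_{*}:\rmH^{i}(Y',\Qlbar)\rightarrow\rmH^{i}(Y,\Qlbar)$, which is the trace over a dense open subset of $Y$. On $\rmT^{i}$, the composite $f_{*}f^{*}$ is multiplication by the degree on each component. In the case of a quotient, $f^{*}f_{*}$ is likewise multiplication by non-zero integers on the $A$-invariants.

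For (3) we may assume that $Y$ and $Y'$ are connected. The mixed K\"unneth component of $\rmH^{2}(Y\times Y',\QQ_{\ell}(1))$ is $\Hom(V_{\ell}\mathrm{Alb}(Y),V_{\ell}\Pic^{0}(Y'))$, and it consists of Tate classes. These are algebraic by \cite{Tate66}.
\end{proof}

\subsection{Reduction of words}
Let $H$ be a connected reductive group over a finite field, with Frobenius endomorphism $\phi$.

\begin{construction}
For a word $\mathbf s=(s_{1},\dots,s_{r})$ in the simple reflections of $H$, let $\DL(\mathbf s)$ be the variety of sequences $(B_{0},\dots,B_{r})$ of Borel subgroups such that $B_{r}=\phi(B_{0})$ and $(B_{i-1},B_{i})$ is in relative position $s_{i}$. Allowing $B_{i-1}=B_{i}$ gives a smooth projective variety $\DLbar(\mathbf s)$ of pure dimension $r$, in which $\DL(\mathbf s)$ is dense. For a reduced word, $\DL(\mathbf s)$ is the usual Deligne--Lusztig variety.
\end{construction}

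These varieties depend only on the adjoint group. We use the following standard operations; see \cite[\S1]{DL} and \cite{DMR}.
\begin{itemize}
\item[(R1)] Braid relations do not change $\DL(\mathbf s)$. The shift $(s_{1},\dots,s_{r})\mapsto(s_{2},\dots,s_{r},\phi s_{1})$ does not change its perfection. We write $\sim$ for the equivalence relation generated by these moves.
\item[(R2)] The variety $\DL(s,s,s_{3},\dots,s_{r})$ is birational to $\PP^{1}\times\DL(s,s_{3},\dots,s_{r})$, by forgetting $B_{1}$ on the dense open subset where $B_{0}\neq B_{2}$.
\item[(R3)] If all letters lie in a $\phi$-stable set of simple reflections, with parabolic subgroup $P$, then $\DL(\mathbf s)$ is $H^{\phi}\times^{P^{\phi}}\DL'(\mathbf s)$, where $\DL'(\mathbf s)$ is the variety for the Levi quotient of $P$.
\item[(R4)] If the Dynkin diagram is a disjoint union of two $\phi$-stable diagrams, then $\DL(\mathbf s)$ is the product of the varieties of the two subwords.
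\end{itemize}
A \emph{Coxeter word} is a word with exactly one letter from each $\phi$-orbit of simple reflections. For such a word Lusztig \cite[\S2]{Lusztig76} proves the following.
\begin{itemize}
\item[(R5)] The variety $\DL(\mathbf s)$ is affine. If $P$ is a proper $\phi$-stable parabolic subgroup with unipotent radical $R$, then $R^{\phi}\backslash\DL(\mathbf s)$ is, up to a universal homeomorphism, the product of a positive power of $\GG_{m}$ with the variety of a Coxeter word of $P/R$.
\end{itemize}

The next proposition is related to the computations of Rodier \cite{Rodier} for surfaces and of Li--Zhang \cite{LZ} for odd unitary groups.

\begin{proposition}\label{DL}
Suppose that all simple factors of $H$ have type $A$ and that $r\leq3$. Then $\DLbar(\mathbf s)$ is $2$-supersingular.
\end{proposition}
\begin{proof}
We use induction on $r$, the case $r=0$ being clear. By Lemma \ref{birational}, the property depends only on the birational class of the perfection and is stable under products. By (R3) and (R4) we may assume that the word meets every $\phi$-orbit of simple reflections, and that $\phi$ permutes the geometric simple factors $H_{1},\dots,H_{f}$ cyclically.

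Letters in different factors commute. So the first letter belonging to a given factor can be moved to the front, and then shifted into the next factor. Repeating this, we may assume that all letters belong to $H_{1}$. The components of the $B_{i}$ in the other factors are then determined by those in $H_{1}$, and $\DL(\mathbf s)$ is the variety of the same word for $(H_{1},\phi^{f})$. Hence we may assume that the diagram is $A_{n}$, and that $\phi$ acts on it trivially or by the flip.

\emph{Case $(1)$: two letters lie in the same orbit.} Since $r\leq3$, after shifting we may take them to be the first two letters $x,y$. By (R2) and induction, it suffices to find an equivalent word beginning with two equal letters. So we assume that $y=\phi x\neq x$. If $r=2$, then $(x,y)\sim(y,y)$.

Let the word be $(x,y,z)$. If $z=y$, one shift suffices. If $z=x$, then $n=2$ and the word represents the longest element. In this case $\DL(\mathbf s)$ is open in the flag variety, hence rational, and we are done. There remains the case where $z$ lies in a second orbit, so that $n\in\{3,4\}$. If $z$ commutes with $y$, then
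\begin{equation}\label{move1}
(x,y,z)\sim(x,z,y)\sim(x,x,z).
\end{equation}
If it does not, then
\begin{equation}\label{move2}
(x,y,z)\sim(y,z,y)\sim(z,y,z)\sim(y,z,\phi z)\sim(z,\phi z,x).
\end{equation}
For $n=3$ the letter $z$ is the middle vertex, so $\phi z=z$ and \eqref{move2} concludes. Let $n=4$. If $x,y$ are the two end vertices, they commute with each other and $z$ commutes with one of them. After exchanging them if necessary, \eqref{move1} applies. If $x,y$ are the two middle vertices, then either \eqref{move1} applies, or \eqref{move2} leads to a word beginning with the two end vertices.

\emph{Case $(2)$: $\mathbf s$ is a Coxeter word.} Put $Y=\DLbar(\mathbf s)$. If $r=1$, then $Y$ is $\PP^{1}$ or a Hermitian curve, and both are $2$-supersingular. Let $r\geq2$ and $i\in\{1,2\}$. We claim that $\rmH^{i}(Y,\Qlbar)$ has no cuspidal constituent as a representation of $H^{\phi}$.

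The boundary of $Y$ is the disjoint union of the varieties of the proper subwords. By (R3) its cohomology has no cuspidal constituent. So a cuspidal constituent of $\rmH^{i}(Y,\Qlbar)$ occurs in $\rmH^{i}_{c}(\DL(\mathbf s),\Qlbar)$. It is therefore unipotent, and $i\geq r$ since $\DL(\mathbf s)$ is smooth and affine. Thus $i=r=2$, and the adjoint group is $\mathrm{PGL}_{3}$, $\mathrm{PU}_{4}$ or $\mathrm{PU}_{5}$. But $\mathrm{PGL}_{m}$ has no cuspidal unipotent representation for $m\geq2$, and $\mathrm{PU}_{m}$ has one only if $m$ is a triangular number \cite{Lusztig77}. This proves the claim.

Every irreducible constituent of $\rmT^{i}(Y)$ therefore has non-zero invariants under $R^{\phi}$ for some $R$ as in (R5). By (R5) and Lemma \ref{birational} (2), we have $\rmT^{i}(Y)^{R^{\phi}}\cong\rmT^{i}(Y_{R})$, where $Y_{R}$ is a product of projective lines and a compactified Deligne--Lusztig variety of smaller dimension. By induction $Y_{R}$ is $2$-supersingular. It follows that $\rmT^{2}(Y)=0$. A sufficiently divisible power of Frobenius commutes with $H^{\phi}$, and acts by the same power of $p$ on all the spaces $\rmT^{1}(Y)^{R^{\phi}}$. These spaces generate $\rmT^{1}(Y)$ under $H^{\phi}$, which finishes the proof.
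\end{proof}

\section{A Lefschetz theorem for Picard groups}
All schemes in this section are over $\FF$.

\subsection{Descent of divisor classes}
\begin{proposition}\label{descent}
Let $Z$ be projective, and let $f:Z_{0}\rightarrow Z$ be a surjection from a smooth projective variety.
\begin{enumerate}
\item The kernel of $f^{*}$ on $\rmH^{2}(Z,\QQ_{\ell}(1))$ has strictly negative weights.
\item If $v\in\rmH^{2}(Z,\QQ_{\ell}(1))$ is a Tate class and $f^{*}v$ is algebraic, then $v$ is algebraic.
\end{enumerate}
\end{proposition}
\begin{proof}
Using alterations \cite{deJong}, extend $f$ to a proper hypercover $Z_{\bullet}\rightarrow Z$ by smooth projective varieties. By cohomological descent, the kernel in (1) is an extension of subquotients of $\rmH^{1}(Z_{1},\QQ_{\ell}(1))$ and $\rmH^{0}(Z_{2},\QQ_{\ell}(1))$. These have weights $-1$ and $-2$.

Points of abelian varieties over $\FF$ are torsion. So $\Pic(Z_{i})\otimes\QQ_{\ell}$ injects into $\rmH^{2}(Z_{i},\QQ_{\ell}(1))$. The two pullbacks of $f^{*}v$ to $Z_{1}$ agree, and therefore
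\begin{equation*}
f^{*}v\in\ker\bigl(\partial_{0}^{*}-\partial_{1}^{*}:\Pic(Z_{0})\rightarrow\Pic(Z_{1})\bigr)\otimes\QQ_{\ell}.
\end{equation*}
Let $\calL$ lie in this kernel, and choose an isomorphism $\partial_{0}^{*}\calL\cong\partial_{1}^{*}\calL$. The failure of the cocycle condition is a unit on $Z_{2}$, hence a root of unity on each component. After replacing $\calL$ and the isomorphism by a tensor power, we obtain a descent datum. Vector bundles form a stack for the $v$-topology on perfect schemes \cite[Theorem 4.1]{BS}, and proper surjections are $v$-covers. So $\calL$ descends to the perfection of $Z$, whose Picard group is $\Pic(Z)[1/p]$.

It follows that there is an algebraic class $v'$ on $Z$ with $f^{*}v'=f^{*}v$. The difference $v-v'$ is a Tate class, so it vanishes by (1).
\end{proof}

\subsection{Extension of line bundles}
The point of the next proposition is that nothing is assumed about the singularities along the divisor.

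\begin{proposition}\label{extension}
Let $Z$ be reduced and projective, and let $s$ be a section of an ample line bundle $\calO(1)$. Suppose that the non-vanishing locus $S$ of $s$ is dense in $Z$ and smooth of pure dimension at least $4$. Let $D=Z-S$ with its reduced structure.
\begin{enumerate}
\item The map $\rmH^{2}(Z,\QQ_{\ell}(1))\rightarrow\rmH^{2}(D,\QQ_{\ell}(1))$ is injective.
\item The map $\Pic(Z)[1/p]\rightarrow\Pic(D)[1/p]$ is surjective.
\end{enumerate}
\end{proposition}
\begin{proof}
Since $S$ is smooth and affine, Artin vanishing gives $\rmH^{2}_{c}(S,\QQ_{\ell}(1))=0$, and (1) follows.

The section $s$ is a non-zero divisor. Let $\calI\cong\calO(-1)$ be the ideal it generates, and let $D_{n}$ be the subscheme defined by $\calI^{n}$. Let $\omega^{\bullet}$ be the dualizing complex of $Z$. By Serre duality and Serre vanishing, for $n$ large we have
\begin{equation*}
\rmH^{i}(Z,\calI^{n})^{\vee}=\rmH^{0}(Z,\calH^{-i}(\omega^{\bullet})(n)).
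\end{equation*}
For $i\in\{2,3\}$ the coherent sheaf $\calH^{-i}(\omega^{\bullet})$ vanishes on $S$, so it is killed by a power of $s$. Hence there are $e\geq1$ and $n_{0}\geq1$ such that
\begin{equation}\label{prozero}
\rmH^{i}(Z,\calI^{n+e})\rightarrow\rmH^{i}(Z,\calI^{n})\quad\text{is zero for }i\in\{2,3\}\text{ and }n\geq n_{0}.
\end{equation}
We deduce that for $n'\geq n\geq n_{0}+2e$ the map
\begin{equation}\label{obstruction}
\rmH^{2}(Z,\calI^{n}/\calI^{n'})\rightarrow\rmH^{2}(Z,\calI^{n-2e}/\calI^{n'-2e})
\end{equation}
is zero. Indeed, by \eqref{prozero} for $i=3$, the image of a class in $\rmH^{2}(Z,\calI^{n-e}/\calI^{n'-e})$ lifts to $\rmH^{2}(Z,\calI^{n-e})$. By \eqref{prozero} for $i=2$, the lift dies in $\rmH^{2}(Z,\calI^{n-2e})$.

Let $n>n_{0}+4e$ and take $n'=2n-2e$. Both quotients in \eqref{obstruction} are then ideals of square zero. The obstruction to extending a line bundle from $D_{n}$ to $D_{n'}$ lies in the source of \eqref{obstruction}. Its image is the obstruction to extending the restriction of that bundle from $D_{n-2e}$ to $D_{2n-4e}$. So this restriction always extends.

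Now let $\calL$ be a line bundle on $D$, and fix $n_{1}>n_{0}+4e$. A power of the absolute Frobenius of $D_{n_{1}}$ factors through $D$. Hence some $\calL^{\otimes p^{a}}$ extends to a line bundle $\calL_{1}$ on $D_{n_{1}}$. Put $n_{j+1}=2n_{j}-4e$, so that $n_{j}\rightarrow\infty$. We obtain inductively line bundles $\calL_{j}$ on $D_{n_{j}}$ such that $\calL_{j+1}$ and $\calL_{j}$ are isomorphic on $D_{n_{j}-2e}$. Their restrictions to the $D_{n_{j}-2e}$ define a line bundle on the formal completion of $Z$ along $D$, which extends $\calL^{\otimes p^{a}}$.

We apply Grothendieck's algebraization theorem in the form of \cite[Tag 0EL7]{Stacks}. It states that if $\operatorname{depth}\calO_{Z,x}+\dim\overline{\{x\}}>2$ for every $x\in Z-D$, then every vector bundle on the formal completion comes from a vector bundle on an open neighborhood of $D$. In our case this sum equals $\dim S\geq4$. The resulting line bundle is defined outside a closed subset of the smooth variety $S$, so it extends to $Z$.
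\end{proof}

\subsection{Proof of Theorem \ref{criterion}}
Let $X_{\leq m}$ be the union of the strata of dimension at most $m$, which is closed. For $m\geq4$, the complement of $X_{\leq m-1}$ in $X_{\leq m}$ is smooth and affine of pure dimension $m$. So $\rmH^{2}(X,\QQ_{\ell}(1))$ injects into $\rmH^{2}(X_{\leq3},\QQ_{\ell}(1))$.

Let $Z_{0}$ be a disjoint union of smooth projective alterations of the irreducible components of $X_{\leq3}$. By assumption $v$ vanishes on a dense open subset of $Z_{0}$, so it is algebraic on $Z_{0}$. The group $\rmH^{2}(X,\QQ_{\ell}(1))$ is pure of weight zero, so it injects into $\rmH^{2}(Z_{0},\QQ_{\ell}(1))$ by Proposition \ref{descent} (1). Thus $v$ is a Tate class. By Proposition \ref{descent} (2), it is algebraic on $X_{\leq3}$.

Let $m\geq4$, and suppose that $v$ is algebraic on $X_{\leq m-1}$. Let $S$ be a stratum of dimension $m$. Then $v$ is algebraic on $\overline{S}-S$. By Proposition \ref{extension} (2), there is an algebraic class on $\overline{S}$ with the same restriction to $\overline{S}-S$. By Proposition \ref{extension} (1), it equals $v$ on $\overline{S}$. So $v$ is algebraic on every irreducible component of $X_{\leq m}$. Applying Proposition \ref{descent} (2) to alterations of these components, we see that $v$ is algebraic on $X_{\leq m}$. The theorem follows by induction. \qed

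\section{The Galois action in degree two}
We return to the Shimura variety $\Sh$ of \S\ref{groups}.

\subsection{Unitary Satake parameters}
Let $q$ be a prime and let $\pi$ be an irreducible unitary unramified representation of $\GL_{N}(\QQ_{q})$. We order its Satake eigenvalues $\alpha_{1},\dots,\alpha_{N}$ so that $|\alpha_{j}|=q^{-e_{j}}$ with $e_{1}\geq\dots\geq e_{N}$. By the \emph{string} of length $k$ with center $u$ we mean the family $uq^{-(k-1)/2},uq^{-(k-3)/2},\dots,uq^{(k-1)/2}$. By Tadi\'c's classification \cite{Tadic}, the $\alpha_{j}$ form a disjoint union of
\begin{itemize}
\item single strings whose centers have absolute value $1$;
\item pairs of strings of equal length with centers $uq^{\pm t}$, where $|u|=1$ and $0<t<1/2$.
\end{itemize}
There is a string of length $N$ exactly when $\pi$ is one-dimensional.

\begin{lemma}\label{satake}
Suppose that $\pi$ is not one-dimensional.
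\begin{enumerate}
\item For $1\leq a\leq N/2$ we have $e_{1}+\dots+e_{a}\leq a(N-a-1)/2$.
\item If $e_{1}\geq(N-3)/2$, then the $\alpha_{j}$ consist of a string of length $k\in\{N-1,N-2\}$, whose center $u(\pi)$ has absolute value $1$, and of $N-k$ further eigenvalues with $|e_{j}|\leq1/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The sum in (1) is a convex function of each parameter $t$. At $t=0$ and $t=1/2$, a pair of strings of length $k$ has the exponents of two single strings, of lengths $(k,k)$ and $(k+1,k-1)$ respectively. Since $N/2+1\leq N-1$, we may assume that there are only single strings, of lengths $k_{i}\leq N-1$.

Suppose that $a_{i}$ of the $a$ largest exponents come from the $i$-th string. Put $b_{i}=k_{i}-a_{i}$ and $b=N-a=\sum b_{i}$. The sum in (1) is at most $\sum a_{i}b_{i}/2$. If every $b_{i}$ is at most $b-1$, we are done. Otherwise one $b_{i}$ equals $b$ and the others vanish. Then $a_{i}\leq a-1$, and $(a-1)b\leq a(b-1)$ because $a\leq b$.

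For (2), the exponents in a pair of strings are less than $N/4$, and $N/4<(N-3)/2$ as $N\geq7$. So $e_{1}$ belongs to a single string, of length at least $N-2$. At most two eigenvalues remain, and their exponents lie in $[-1/2,1/2]$.
\end{proof}

\subsection{The congruence relation}
Let $\calQ$ be the set of primes $q\neq\ell$ which split completely in $L$ and lie below good primes. It contains all but finitely many of the completely split primes, and $G_{\QQ_{q}}$ is split for $q\in\calQ$. Let $\TT$ be the $\QQ$-algebra generated by the spherical Hecke operators at the primes of $\calQ$. It acts semisimply on the cohomology, and we have a Galois-stable decomposition
\begin{equation*}
\rmH^{2}(\Sh_{\Qbar},\Qlbar(1))=\bigoplus_{\theta\in\Theta}V_{\theta}
\end{equation*}
into non-zero eigenspaces. The finite set $\Theta$ of characters $\TT\rightarrow\CC$ is stable under $\mathrm{Aut}(\CC)$.

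By Matsushima's formula, each $\theta\in\Theta$ comes from an automorphic representation of $G(\AAA)$ which is unitary and has central character of finite order. For a prime $\fq$ of $K$ above $q\in\calQ$, the unitary group at $\fq\cap F$ is identified with $\GL_{N}(K_{\fq})=\GL_{N}(\QQ_{q})$. So $\theta$ determines a unitary unramified representation $\pi_{\fq}$ of this group, with Satake eigenvalues $\alpha_{j}(\fq)$ and exponents $e_{j}(\fq)$. The representation $\pi_{\bar\fq}$ is the contragredient of $\pi_{\fq}$.

We call $\theta$ \emph{trivial} if some $\pi_{\fq}$ is one-dimensional. By strong approximation, every automorphic representation giving rise to such a $\theta$ is one-dimensional. Its eigenspace then consists of classes of invariant forms, which have type $(1,1)$. The set of trivial characters is stable under $\mathrm{Aut}(\CC)$. By the Lefschetz $(1,1)$-theorem, the sum of their eigenspaces is therefore spanned by divisor classes.

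We use the congruence relation at split primes, which is due to Wedhorn \cite{Wedhorn}. For a prime $\fQ$ of $L$ above $q\in\calQ$, it says that $\Frob_{\fQ}$ on $\rmH^{2}(\Sh_{\Qbar},\Qlbar)$ is annihilated by the Hecke polynomial $P_{\fQ}$, which has coefficients in $\TT$. The roots of $\theta(P_{\fQ})$ are the numbers
\begin{equation}\label{roots}
q^{d/2}\,z_{\fQ}\prod_{\iota\in\Phi}\ \prod_{j\in J_{\iota}}\alpha_{j}(\iota^{-1}\fQ),\qquad J_{\iota}\subset\{1,\dots,N\},\quad|J_{\iota}|=r_{\iota}.
\end{equation}
Here $z_{\fQ}$ is a value of the central character, so it is a root of unity. Other normalizations replace all the $\pi_{\fq}$ by their contragredients, which has no effect on what follows.

\begin{proposition}\label{character}
Let $\theta\in\Theta$ be non-trivial.
\begin{enumerate}
\item We have $\sum_{\iota\in\Phi}r_{\iota}\leq2$, and every $\pi_{\fq}$ satisfies the hypothesis of Lemma \ref{satake} (2). We put $u(\fq)=u(\pi_{\fq})$, so that $u(\bar\fq)=u(\fq)^{-1}$.
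\item For every $\fQ$ above $q\in\calQ$, the polynomial $\theta(P_{\fQ})$ has exactly one root of absolute value $q$.
\item All irreducible constituents of $V_{\theta}$ as a representation of $\Gal(\Qbar/L)$ are equal to one character $\chi_{\theta}$. For $\fQ$ as in (2), it satisfies
\begin{equation*}
\chi_{\theta}(\Frob_{\fQ})=z_{\fQ}\prod_{\iota\in\Phi}u(\iota^{-1}\fQ)^{r_{\iota}}.
\end{equation*}
\end{enumerate}
\end{proposition}
\begin{proof}
Put $a=\sum_{\iota\in\Phi}r_{\iota}$. The eigenvalues of $\Frob_{\fQ}$ on $\rmH^{2}$ have absolute value $q$ by Deligne's theorem. So at least one of the roots \eqref{roots} has absolute value $q$. For any such root, Lemma \ref{satake} (1) gives
\begin{equation*}
\frac d2-1=\sum_{\iota\in\Phi}\sum_{j\in J_{\iota}}e_{j}(\iota^{-1}\fQ)\leq\sum_{\iota\in\Phi}\frac{r_{\iota}(N-r_{\iota}-1)}{2}=\frac d2-\frac a2.
\end{equation*}
Hence $a\leq2$. There are three cases, and in each of them Lemma \ref{satake} (2) applies at $\iota^{-1}\fQ$ for the $\iota\in\Phi$ with $r_{\iota}>0$.
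\begin{itemize}
\item Suppose that $a=1$. Then $e_{j}=(N-3)/2$. This forces $k=N-2$ and $j=1$.
\item Suppose that $r_{\iota}=1$ for two elements of $\Phi$. At both of them $e_{j}=(N-2)/2$. This forces $k=N-1$ and $j=1$.
\item Suppose that $r_{\iota}=2$ for one element of $\Phi$. Then $e_{j}+e_{j'}=N-3$. For $k=N-2$ we would have $e_{1}+e_{2}=N-4$. So $k=N-1$ and $\{j,j'\}=\{1,2\}$.
\end{itemize}
In all cases the root is unique, and it equals $q$ times the expression in (3). For fixed $\iota$, the prime $\iota^{-1}\fQ$ runs through all primes of $K$ above $q$ as $\fQ$ varies. This proves (1) and (2).

It follows that $\Frob_{\fQ}$ has a single eigenvalue on $V_{\theta}$. These primes $\fQ$ have density one in $L$. By the Chebotarev density theorem, every element of $\Gal(\Qbar/L)$ has a single eigenvalue on $V_{\theta}$. The image in $\mathrm{PGL}(V_{\theta})$ is thus unipotent, and Kolchin's theorem gives (3).
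\end{proof}

\subsection{Characters of finite order}
\begin{proposition}\label{finite}
Let $\theta$ be non-trivial, and let $\fP\nmid\ell$ be a good regular prime. If $\chi_{\theta}(\Frob_{\fP})$ is a root of unity, then $\chi_{\theta}$ has finite order.
\end{proposition}
\begin{proof}
The character $\chi=\chi_{\theta}$ is Hodge--Tate \cite{Faltings}, so it comes from an algebraic Hecke character of $L$ \cite[Chapter III]{Serre}. We view it as a function on the group of ideals generated by the good primes not above $\ell$, written additively. Let $n=\sum n_{g}g\in\ZZ[\Delta]$ be its infinity type. Up to a root of unity, the value of $\chi$ on a principal ideal $(x)$ is $\prod_{g}g(x)^{n_{g}}$. All conjugates of this value have absolute value $1$, by Deligne's theorem. Kronecker's theorem now shows that $\chi(\mathfrak a)$ is a root of unity if and only if $n\mathfrak a=0$.

Fix $\fQ$ above a prime of $\calQ$. For $m\in M_{K}$ with integer values, put $u_{\fQ}(m)=\prod_{\iota\in\Sigma}u(\iota^{-1}\fQ)^{m(\iota)}$. By Proposition \ref{character}, for all $g\in\Delta$ we have
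\begin{equation*}
\chi(g^{-1}\fQ)^{2}=u_{\fQ}(g\Psi)
\end{equation*}
up to a root of unity. Let $y\mapsto y^{*}$ be the anti-involution of $\QQ[\Delta]$ with $g^{*}=g^{-1}$. If $y\in\ZZ[\Delta]$ satisfies $y\Psi=0$, then $\chi(y^{*}\fQ)$ is a root of unity, so $ny^{*}\fQ=0$. The group $\Delta$ acts freely on the conjugates of $\fQ$, so $ny^{*}=0$. We have shown that
\begin{equation}\label{annihilator}
y\Psi=0\ \Longrightarrow\ yn^{*}=0\qquad\text{for all }y\in\QQ[\Delta].
\end{equation}

Put $\epsilon=\sum_{g\in\Delta_{\fP}}g$. The hypothesis gives $n\fP=0$. This means that $n\epsilon=0$, or equivalently $\epsilon n^{*}=0$. Since $\fP$ is regular, there is $y\in\QQ[\Delta]$ with $(1-y\epsilon)\Psi=0$. By \eqref{annihilator} we get $n^{*}=y\epsilon n^{*}=0$. So $\chi$ has finite order.
\end{proof}

\begin{proposition}\label{char0}
Let $\Theta_{0}\subset\Theta$ be the set of $\theta$ which are trivial or for which $\chi_{\theta}$ has finite order. Then $\bigoplus_{\theta\in\Theta_{0}}V_{\theta}$ is spanned by classes of divisors on $\Sh_{\Qbar}$.
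\end{proposition}
\begin{proof}
We have already treated the trivial characters. Let $\Theta_{1}$ be the set of non-trivial elements of $\Theta_{0}$, and fix $\fQ$ above $q\in\calQ$. This prime is regular, as its decomposition group is trivial. By Propositions \ref{character} and \ref{finite}, a non-trivial $\theta$ lies in $\Theta_{1}$ if and only if $\theta(P_{\fQ})$ has a root equal to $q$ times a root of unity.

This condition is preserved by $\mathrm{Aut}(\CC)$. Hence an element $t\in\TT$ acts on $\rmH^{2}$ as the projector onto $\bigoplus_{\theta\in\Theta_{1}}V_{\theta}$. All Hodge--Tate weights of this sum are zero. The Hodge--Tate decomposition \cite{Faltings} is compatible with Hecke correspondences, so $t$ kills $\rmH^{2}(\Sh,\calO)$ and $\rmH^{0}(\Sh,\Omega^{2})$. Thus $t\rmH^{2}(\Sh(\CC),\QQ)$ is a rational Hodge structure of type $(1,1)$. It is spanned by divisor classes by the Lefschetz $(1,1)$-theorem, and the N\'eron--Severi groups over $\Qbar$ and $\CC$ agree.
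\end{proof}

\section{Tate classes on the special fiber}
\subsection{Proof of Theorem \ref{main}}
Suppose that $\fP$ is balanced, and let $v\in\rmH^{2}(X,\QQ_{\ell}(1))$. By Theorem \ref{EO}, the Ekedahl--Oort stratification satisfies both assumptions of Theorem \ref{criterion}.

Let $C$ be an irreducible component of a stratum of dimension at most $3$. By Propositions \ref{dominate} and \ref{DL}, there is a connected $2$-supersingular variety $Y$ with a dominant generically finite rational map $Y\dashrightarrow C$. We apply Lemma \ref{birational} (1) to the composite $Y\dashrightarrow X$. Since $\rmT^{2}(Y)=0$, the pullback of $v$ vanishes on a dense open subset of $Y$. After shrinking, this open subset is finite and flat over a dense open subset of $C$, up to a Frobenius twist. Taking the trace shows that $v$ vanishes on the latter. So $v$ is algebraic by Theorem \ref{criterion}, which proves (1).

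Suppose that $\fP$ is regular. Smooth and proper base change identifies $\rmH^{2}(X,\Qlbar(1))$ with $\bigoplus_{\theta}V_{\theta}$. If a Tate class has a non-zero component in $V_{\theta}$ with $\theta$ non-trivial, then $\chi_{\theta}(\Frob_{\fP})$ is a root of unity. By Proposition \ref{finite} we have $\theta\in\Theta_{0}$. So every Tate class lies in $\bigoplus_{\theta\in\Theta_{0}}V_{\theta}$, and (2) follows from Proposition \ref{char0}.

Finally, $\Psi\neq0$ because $d>0$. If $M_{K}$ is irreducible, it is generated by any non-zero element. Every prime is then balanced or regular. \qed

\subsection{Proof of Theorem \ref{main-general}}
Write $S(\CC)=\Gamma\backslash\calD$. If $h^{2,0}(S)=0$, then $\rmH^{2}$ is spanned by divisor classes in characteristic zero, and hence on every smooth reduction. So we assume that $h^{2,0}(S)\neq0$.

The degrees in which holomorphic forms can occur on compact irreducible quotients are known \cite{Parthasarathy,VZ}. Degree $2$ occurs only if $\calD$ is a ball, a product of two balls, the domain of $\mathrm{SU}(m,2)$, or the Siegel half space of genus $2$. The last has dimension $3$ and is excluded. So the group has type $A_{N-1}$, and $\dim S$ is $N-1$, $2(N-1)$ or $2(N-2)$. As $\dim S\geq11$, we get $N\geq7$.

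The simply connected group is thus the special unitary group of a central simple algebra of degree $N$ with an involution of the second kind over a CM field $K$. It is the derived group of a PEL datum as in \S\ref{groups}, with connected domain $\calD$. For $U$ small enough, a connected component of $\Sh(\CC)$ is a finite \'etale cover of $S(\CC)$. This cover is defined over a number field, and it extends to smooth projective models away from finitely many primes. Pullback and trace show that both the equality $\rho=b_{2}$ and the Tate conjecture for divisors pass from a reduction of the cover to the corresponding reduction of $S$.

All but finitely many primes are good. The rational primes whose Frobenius element in $\Delta$ is complex conjugation have density $1/|\Delta|$, and every prime of $L$ above them is balanced. Hence (1) follows from Theorem \ref{main} (1), and (2) follows from the last assertion of that theorem. \qed

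\end{document}
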